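\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Sp{\mathbb{S}}
\def\K{\mathcal{K}}
\def\e{\varepsilon}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{The Gelfand problem in the ellipsoid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using a cone of functions which are monotone in the angular variables, we study the large solutions of the Dirichlet problem for
$$
-\Delta u=\lambda e^u
$$
in a class of domains of $\R^N$ which contains all ellipsoids. For $3\le N\le 10$, we show that they accumulate on solutions with a single, asymptotically radial singularity. For $3\le N\le 9$, we prove that the infinite multiplicity found by Gelfand and by Joseph and Lundgren in the ball occurs in an open and dense set of these domains, and in almost every ellipsoid. No closeness to a ball is required.
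\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the Gelfand problem
\begin{equation}\label{P}
\left\{
\begin{aligned}
-\Delta u&=\lambda e^u&&\qquad\text{in }\Omega,\\
u&=0&&\qquad\text{on }\partial\Omega,
\end{aligned}
\right.
\end{equation}
where $\lambda>0$ and $\Omega\subset\R^N$ is a smooth bounded domain with $N\ge3$, so that the nonlinearity is supercritical. In the unit ball, \eqref{P} has the singular solution $-2\log|x|$ for $\lambda=2(N-2)$, and the classical solutions form a curve which tends to it. If $3\le N\le9$, the parameter $\lambda$ oscillates around $2(N-2)$ along this curve, and so there are infinitely many classical solutions for one value of $\lambda$. This goes back to Gelfand \cite{Ge} for $N=3$ and to Joseph and Lundgren \cite{JL} in general. The proof is a phase plane analysis, and it is a long-standing problem to decide whether these phenomena survive without radial symmetry; see \cite{BV,DD} for questions on singular solutions in other domains. The main obstruction is the lack of control on the way in which solutions blow up. Even the possible profiles of an isolated singularity form a large set, see \cite{BVV,Mi}.

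Let us recall what is known outside the ball. For $N\le9$, the branch of minimal solutions turns back \cite{CR}. For $3\le N\le 9$, the work of Dancer \cite{D00,D08} and of Dancer and Farina \cite{DF} shows that the Morse index of large solutions is unbounded, and that the branch has infinitely many turning or bifurcation points. These results do not locate the corresponding values of $\lambda$, and thus do not give many solutions for the same $\lambda$. Singular solutions close to the radial one were constructed by R\'eba\"\i\ \cite{Re} for $N=3$, and by D\'avila and Dupaigne \cite{DD} in small deformations of the ball for $N\ge4$. For supercritical powers, Wang and Wei \cite{WW} obtained singular weak solutions in convex domains, by a method which does not identify the profile of the singularity.

Our aim is to show that angular monotonicity can replace radial symmetry in this problem. The idea comes from Boscaggin, Colasuonno, Noris and Weth \cite{BCNW}, who solved a supercritical equation in an annulus within a cone of axially symmetric functions decreasing from the equator to the poles. Their argument rests on two facts: the angular derivative obeys a maximum principle, and a function in the cone is controlled by its values on the equator, which lowers the effective dimension. Such cones have since been used for the H\'enon equation, also in domains containing the origin \cite{CM,GG}. In all these works the cone serves to exclude concentration. Here concentration does take place, and we use the cone to determine its shape.

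We need some notation. A function is called \emph{even} if it is even in each variable separately. We write $r=|x|$, and we denote by
$$
D_{ij}:=x_i\partial_j-x_j\partial_i
$$
the angular derivative in the $(x_i,x_j)$-plane. If $\Omega$ is symmetric with respect to the coordinate hyperplanes, we consider the cone
\begin{equation}\label{cone}
\K(\Omega):=\left\{v\in C^1(\Omega\setminus\{0\})\,:\,
\begin{aligned}
&v\text{ is even},\quad x_i\,\partial_iv\le0\ \text{ for all }i,\\
&x_ix_j\,D_{ij}v\le0\ \text{ for all }i<j
\end{aligned}\right\}.
\end{equation}
A function $P\in C^\infty(\R^N\setminus\{0\})$ is \emph{admissible} if it is positive, homogeneous of degree two, and $-P\in\K(\R^N)$. We set $P(0)=0$ and work in the smooth domain $\Omega=\{P<1\}$. Up to a rigid motion, every ellipsoid is of this form, since $\sum_i x_i^2/a_i^2$ is admissible for $a_1\ge\dots\ge a_N>0$. By a \emph{singular solution} we mean a pair $(\lambda,u)$, with $u\in C^2(\overline\Omega\setminus\{0\})$, which solves \eqref{P} away from the origin and satisfies
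\begin{equation}\label{sing}
u(x)=-2\log|x|+\log\frac{2(N-2)}{\lambda}+o(1)\qquad\text{as }x\to0.
\end{equation}
Our first result describes all large solutions.

\begin{theorem}\label{thm1}
Let $\Omega=\{P<1\}$ with $P$ admissible. Suppose that $3\le N\le10$, or that $N\ge11$ and $P$ is radial in the first $N-9$ variables.
\begin{itemize}
\item[(i)] There is $C>1$ such that every classical solution of \eqref{P} with $\|u\|_\infty\ge C$ satisfies $C^{-1}\le\lambda\le C$ and
$$
\bigl|u(x)+2\log\bigl(|x|+e^{-\|u\|_\infty/2}\bigr)\bigr|\le C\qquad\text{in }\Omega.
$$
\item[(ii)] There are classical solutions $(\lambda_k,u_k)$ with $\|u_k\|_\infty\to\infty$. Every such sequence has a subsequence converging in $\R\times H^1_0(\Omega)$ to a singular solution.
\end{itemize}
\end{theorem}

The proof has three steps. Moving planes and a maximum principle for $D_{ij}u$ place every solution in the cone. The reduction of dimension in the cone, together with a Liouville theorem of Farina \cite{Fa}, gives the bound $\lambda e^u\le C/r^2$. Finally, an integral identity shows that the cone contains only one scale invariant solution, the radial one (Lemma~\ref{le:rigid}).

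\medskip

We now turn to multiplicity. We set
$$
\kappa:=\frac{N-2}{2}\qquad\text{and, if }N\le9,\qquad\omega:=\sqrt{4\kappa-\kappa^2}=\frac{\sqrt{(N-2)(10-N)}}{2}.
$$
We say that $\Omega$ has the \emph{Gelfand property} if there are a singular solution $(\lambda_*,u_*)$ and a continuous curve $(0,\e_0)\ni\e\mapsto(\lambda_\e,u_\e)\in\R\times C(\overline\Omega)$ of classical solutions, with $\lambda_\e e^{u_\e(0)}=\e^{-2}$, such that, as $\e\to0$, we have $u_\e\to u_*$ locally uniformly in $\overline\Omega\setminus\{0\}$ and
\begin{equation}\label{osc}
\lambda_\e=\lambda_*+\e^{\kappa}\bigl(A\cos(\omega\log\e+\vartheta)+o(1)\bigr)\qquad\text{for some }A>0,\ \vartheta\in\R.
\end{equation}
By the intermediate value theorem, \eqref{P} then has infinitely many classical solutions for $\lambda=\lambda_*$, and the number of solutions tends to infinity as $\lambda\to\lambda_*$. Our main result is the following.

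\begin{theorem}\label{thm2}
Let $3\le N\le9$, let $P$ be admissible, and set
\begin{equation}\label{path}
P_s:=(1-s)|x|^2+sP,\qquad\Omega_s:=\{P_s<1\},\qquad s\in[0,1].
\end{equation}
Then $\Omega_s$ has the Gelfand property for all but finitely many $s\in[0,1]$. Moreover, $\{P<1\}$ has the Gelfand property for all $P$ in an open and dense subset of the admissible functions, with respect to the norm of $C^3(\Sp^{N-1})$.
\end{theorem}

\begin{corollary}\label{cor}
Let $3\le N\le 9$. For all $(a_1,\dots,a_N)$ in an open subset of full measure of $(0,\infty)^N$, problem \eqref{P} in the ellipsoid with semiaxes $a_1,\dots,a_N$ has infinitely many classical solutions for some $\lambda>0$. For the semiaxes $(1,\dots,1,a)$, this holds for all $a$ outside a set with no accumulation point in $(0,\infty)$.
\end{corollary}

We know of no earlier proof of infinite multiplicity for \eqref{P} in a convex domain other than a ball. In contrast with \cite{DD,Re}, the domains above may be arbitrarily far from a ball, although they have to be symmetric. We stress that Theorem~\ref{thm1} has no exceptional domains, while we do not know whether the exceptional set in Theorem~\ref{thm2} is empty.

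To prove Theorem~\ref{thm2}, we replace the core of a \emph{nondegenerate} singular solution with a rescaled entire radial solution, whose oscillating tail produces \eqref{osc}. For radial problems this mechanism is classical, see \cite{BuN}. The real difficulty is to find a nondegenerate singular solution far from the ball. The cone makes the set of all singular solutions along the path \eqref{path} compact, and we deduce from this that the number of nondegenerate ones is odd for all but finitely many $s$. This use of real analyticity is in the spirit of \cite{D73,BT}.

\medskip

Section~\ref{sec2} contains the properties of solutions in the cone. Theorem~\ref{thm1} is proved in Section~\ref{sec3}, and Section~\ref{sec4} is devoted to Theorem~\ref{thm2} and Corollary~\ref{cor}.

\section{Preliminary results}\label{sec2}

From now on, $P$ is as in Theorem~\ref{thm1}. The functions $P_s$ in \eqref{path} satisfy the same assumptions, and $\Omega$ denotes any of the domains $\Omega_s$. We fix $\rho>0$ with $\overline{B_{2\rho}}\subset\Omega_s$ for all $s\in[0,1]$. In Sections~\ref{sec2} and \ref{sec3}, constants depend only on $N$, $P$ and $\rho$.

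Setting $\mu=\log\lambda$ and $v=u+\mu$, we rewrite \eqref{P} as
\begin{equation}\label{Pv}
-\Delta v=e^v\quad\text{in }\Omega,\qquad v=\mu\quad\text{on }\partial\Omega.
\end{equation}
We shall always write
$$
V(x):=\log\frac{4\kappa}{r^2},\qquad w:=v-V,
$$
so that $-\Delta V=e^V$ and \eqref{sing} means that $w\to0$ at the origin. In the variables $t=\log r$ and $\theta=x/r\in\Sp:=\Sp^{N-1}$, the equation reads
\begin{equation}\label{cyl}
w_{tt}+2\kappa w_t+\Delta_\Sp w+4\kappa(e^w-1)=0.
\end{equation}
By interior estimates for \eqref{cyl}, a singular solution satisfies $r|\nabla w|+r^2|\nabla^2w|\to0$ as $r\to0$. In particular $v-\mu\in H^1_0(\Omega)$, and \eqref{Pv} holds weakly across the origin. In this section, a \emph{solution} of \eqref{Pv} is either a classical or a singular one. In both cases $v>\mu$ in $\Omega$, by the maximum principle.

\subsection{Solutions belong to the cone}
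Let $m:=\max\{1,N-9\}$ and $\Omega^i:=\Omega\cap\{x_i>0\}$. The next lemma plays the role of \cite[Lemma 2.1]{BCNW}.

\begin{lemma}\label{le:cone}
Every solution $v$ of \eqref{Pv} belongs to $\K(\Omega)$ and satisfies
\begin{equation}\label{stable}
\int_{\Omega^i}\bigl(|\nabla\varphi|^2-e^v\varphi^2\bigr)\,dx\ge0\qquad\text{for all }\varphi\in H^1_0(\Omega^i),\ i=1,\dots,N.
\end{equation}
Moreover, $D_{ij}v\equiv0$ whenever $D_{ij}P_s\equiv0$, in particular for $i<j\le m$.
\end{lemma}

\begin{proof}
The domain is symmetric and convex in each coordinate direction. Hence the moving plane method \cite{GNN,BeN} shows that $v$ is even and that $\partial_iv<0$ in $\Omega^i$. The proof in \cite{BeN} also covers singular solutions. Indeed, let $\tau>0$ and let $v^\tau$ be the reflection of $v$ across $\{x_i=\tau\}$. In the cap $\Omega\cap\{x_i>\tau\}$ the function $v$ is bounded, while $v^\tau\to+\infty$ at the reflected origin. So the part of the cap where $v^\tau<v$ stays away from that point, and there $v^\tau-v$ solves a linear equation with a bounded coefficient, locally uniformly in $\tau>0$. This is all that the maximum principle in sets of small measure requires.

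Let $L:=\Delta+e^v$. Since $-\partial_iv$ is a positive solution of $Lh=0$ in $\Omega^i$, testing with $\varphi^2/h$ gives \eqref{stable} for $\varphi\in C^\infty_c(\Omega^i)$. The general case follows by density and Hardy's inequality.

Now fix $i<j$, and let $\psi:=D_{ij}v$ and $Q:=\Omega^i\cap\Omega^j$. Since $D_{ij}$ commutes with the Laplacian, $L\psi=0$ in $Q$. By evenness, $\psi=0$ where $x_ix_j=0$. On $\partial\Omega$, the vector $\nabla v$ is a nonpositive multiple of $\nabla P_s$, so that $\psi\le0$ on $\partial Q\setminus\{0\}$. Furthermore, $\psi$ and $r|\nabla\psi|$ are bounded. As $N\ge3$, a cutoff at the origin shows that $\varphi:=\psi^+1_Q$ belongs to $H^1_0(\Omega^i)$ and may be used as a test function in $L\psi=0$. Thus $\varphi$ gives equality in \eqref{stable}, and therefore it is a weak solution of $L\varphi=0$ in the connected set $\Omega^i$. It is nonnegative and vanishes for $x_j<0$, so $\varphi\equiv0$ by the strong maximum principle. Hence $\psi\le0$ in $Q$, and $v\in\K(\Omega)$ by evenness. If $D_{ij}P_s\equiv0$, the same argument applies to $-\psi$.
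\end{proof}

\subsection{A priori estimates in the cone}
If $v\in\K(\Omega)$, successive rotations in the planes $(x_1,x_j)$, $j=2,\dots,N$, give
\begin{equation}\label{axis}
v(x)\le v(|x|e_1)\qquad\text{for }0<|x|\le2\rho.
\end{equation}
We combine this inequality with the following theorem of Farina \cite{Fa}: if $2\le n\le9$, there is no solution $v\in C^2(\R^n)$ of $-\Delta v=e^v$ which is stable, i.e., such that $\int e^v\varphi^2\le\int|\nabla\varphi|^2$ for all $\varphi\in C^1_c(\R^n)$.

\begin{lemma}\label{le:upper}
Every solution of \eqref{Pv} satisfies $r^2e^v+r|\nabla v|\le C$ in $\overline\Omega\setminus\{0\}$.
\end{lemma}

\begin{proof}
Let $d(r):=\min\{r,2\rho-r\}$. For every solution, $d(r)^2e^{v(re_1)}$ extends continuously to $[0,2\rho]$, with values at most $4\kappa$ at the endpoints. Suppose that its maximum diverges along a sequence of solutions $v_k$. Let $r_k$ be a maximum point, and set
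$$
\ell_k:=e^{-v_k(r_ke_1)/2},\qquad\tilde v_k(y):=v_k(r_ke_1+\ell_ky)+2\log\ell_k.
$$
Then $d(r_k)/\ell_k\to\infty$ and $\tilde v_k(0)=0$. By \eqref{axis} and the choice of $r_k$,
$$
\tilde v_k(y)\le2\log\frac{d(r_k)}{d(r_k)-\ell_k|y|}\qquad\text{for }|y|<d(r_k)/\ell_k.
$$
By Harnack's inequality and elliptic estimates, a subsequence converges in $C^2_{\rm loc}(\R^N)$ to a solution of $-\Delta\tilde v=e^{\tilde v}$ with $\tilde v\le0=\tilde v(0)$. By Lemma~\ref{le:cone} with $i=1$, the function $\tilde v$ is stable and $\partial_1\tilde v\le0$. Since $\partial_1\tilde v(0)=0$, the strong maximum principle gives $\partial_1\tilde v\equiv0$. For $2\le j\le m$, the identity $D_{1j}v_k=0$ reads
$$
(r_k/\ell_k+y_1)\,\partial_j\tilde v_k=y_j\,\partial_1\tilde v_k,
$$
whence $\partial_j\tilde v\equiv0$. So $\tilde v$ is a solution in $\R^{N-m}$. It is stable there, as one sees by multiplying a test function with a slowly varying cutoff in the first $m$ variables. As $2\le N-m\le9$, this contradicts Farina's theorem.

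By \eqref{axis}, we conclude that $r^2e^v\le C$ in $B_\rho$. This extends to $\Omega$ because $v$ is nonincreasing along rays. Finally, the Green functions of the domains $\Omega_s$ satisfy $|\nabla_xG(x,y)|\le C|x-y|^{1-N}$, see \cite{GW}, and therefore
$$
|\nabla v(x)|\le C\int_{\R^N}|x-y|^{1-N}|y|^{-2}\,dy=\frac{C'}{|x|}.\qedhere
$$
\end{proof}

For the lower bound we use, as in \cite{BVV}, the Lyapunov functional of \eqref{cyl}. We set $R(z):=e^z-1-z\ge0$ and
$$
E(t):=\frac1{|\Sp|}\int_\Sp\Bigl(\frac12|\nabla_\Sp w|^2-\frac12w_t^2-4\kappa R(w)\Bigr)d\theta,\qquad t\le\log\rho.
$$
Multiplying \eqref{cyl} by $w_t$, we find
\begin{equation}\label{mono}
E'(t)=\frac{2\kappa}{|\Sp|}\int_\Sp w_t^2\,d\theta\ge0.
\end{equation}
For a singular solution we have $E(-\infty)=0$, and thus $E\ge0$.

\begin{lemma}\label{le:two}
Let $v$ be a solution of \eqref{Pv}. Set $\e:=e^{-v(0)/2}$ if $v$ is classical, and $\e:=0$ if $v$ is singular. If $\e\le\rho$, then
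$$
|\mu|\le C\qquad\text{and}\qquad|v+2\log(\e+r)|\le C\quad\text{in }\overline\Omega\setminus\{0\}.
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{le:upper}, $w\le C$ and $|w_t|+|\nabla_\Sp w|\le C$. Hence the oscillation of $v$ on spheres is bounded, and $|E(t)-4\kappa w(t,\theta)|\le C$. So \eqref{mono} yields
\begin{equation}\label{almost}
w(t,\theta)\ge w(t',\theta)-C\qquad\text{for }t'\le t\le\log\rho.
\end{equation}
In the singular case we let $t'\to-\infty$ and get $|w|\le C$ in $B_\rho\setminus\{0\}$. In the classical case we have $v\le v(0)$, so the mean of $v$ over $\partial B_r$ is at least $v(0)-r^2e^{v(0)}/(2N)$. Therefore $|v+2\log\e|\le C$ in $\overline{B_\e}$, and \eqref{almost} with $t'=\log\e$ gives $|w|\le C$ for $\e\le r\le\rho$. In both cases, integrating the gradient bound along rays, we obtain $|v|\le C$ in $\overline\Omega\setminus B_\rho$, which includes the bound on $\mu$.
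\end{proof}

\subsection{Scale invariant solutions in the cone}

\begin{lemma}\label{le:rigid}
Let $w\in C^\infty(\Sp)$ be a solution of \eqref{cyl} which is independent of $t$. If $v=V+w\in\K(\R^N)$, then $w\equiv0$.
\end{lemma}

\begin{proof}
Fix $i<j$. The functions $\psi:=D_{ij}v$ and $\xi:=x_i\partial_jv$ are homogeneous of degree $0$, while $\zeta:=\partial_i\partial_jv$ is homogeneous of degree $-2$. With $L=\Delta+e^v$, differentiation of the equation gives
$$
L\psi=0,\qquad L\xi=2\zeta,\qquad L\zeta=-e^v\,\partial_iv\,\partial_jv\qquad\text{in }\R^N\setminus\{0\}.
$$
In terms of the symmetric operator $L_\Sp:=\Delta_\Sp+e^v$ on the unit sphere, this means that
$$
L_\Sp\psi=0,\qquad L_\Sp\xi=2\zeta,\qquad L_\Sp\zeta-2(N-4)\zeta=-e^v\,\partial_iv\,\partial_jv.
$$
Testing the second equation with $\psi$, we get $\int_\Sp\zeta\psi\,d\theta=0$. Testing the third one with $\psi$, we then get
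\begin{equation}\label{identity}
\int_\Sp e^v\,\partial_iv\,\partial_jv\,D_{ij}v\,d\theta=0.
\end{equation}
By \eqref{cone}, the integrand is nonpositive, so it vanishes identically. Now $x\cdot\nabla v=-2$, so $\partial_iv(e_i)=-2$, and the strong maximum principle shows that $\partial_iv\ne0$ for $x_i\neq0$. The same holds for $\partial_jv$. Hence $D_{ij}v\equiv0$ for all $i<j$. Thus $w$ is constant, and \eqref{cyl} gives $w=0$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec3}

\begin{lemma}\label{le:limit}
Let $v_k=V+w_k\in\K(B_\rho)$ solve $-\Delta v_k=e^{v_k}$ in $B_\rho\setminus\{0\}$, with $\sup_k\|w_k\|_\infty<\infty$, and let $E_k$ be the corresponding Lyapunov functionals. If $t_k\to-\infty$ and
\begin{equation}\label{flat}
E_k(t_k+T)-E_k(t_k-T)\to0\qquad\text{for every }T>0,
\end{equation}
then $w_k(t_k,\cdot)\to0$ uniformly. In particular, if $v=V+w\in\K(B_\rho)$ solves the equation in $B_\rho\setminus\{0\}$ and $w$ is bounded, then $w\to0$ at the origin.
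\end{lemma}

\begin{proof}
By elliptic estimates, every subsequence of $w_k(t_k+\cdot,\cdot)$ has a further subsequence which converges in $C^2_{\rm loc}(\R\times\Sp)$ to a solution $w_\infty$ of \eqref{cyl}. By \eqref{mono} and \eqref{flat}, $w_\infty$ is independent of $t$. The conditions in \eqref{cone} are preserved under dilations, addition of constants and $C^1_{\rm loc}$ limits, so $V+w_\infty\in\K(\R^N)$. Hence $w_\infty=0$ by Lemma~\ref{le:rigid}. For a single bounded $w$, the function $E$ is monotone and bounded near $-\infty$, so \eqref{flat} holds for every sequence $t_k\to-\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
A classical solution satisfies $0\le-\Delta u\le e^{v(0)}=\e^{-2}$, whence $\|u\|_\infty\le C\e^{-2}$. So $\e\le\rho$ if $\|u\|_\infty$ is large. Since $\|u\|_\infty=-2\log\e-\mu$, assertion (i) follows from Lemma~\ref{le:two}.

The map $u\mapsto(-\Delta)^{-1}e^u$ is compact in $C(\overline\Omega)$. By the global continuation theorem \cite{Ra}, the solutions of $u=\lambda(-\Delta)^{-1}e^u$ form an unbounded subset of $[0,\infty)\times C(\overline\Omega)$. Testing with the first Dirichlet eigenfunction shows that $\lambda$ is bounded on this set. Hence there are solutions with $\|u_k\|_\infty\to\infty$.

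For any such sequence, (i) and elliptic estimates give a subsequence with $\lambda_k\to\lambda_*>0$ and $u_k\to u_*$ in $C^2_{\rm loc}(\overline\Omega\setminus\{0\})$. Since $|\nabla u_k|\le C/r\in L^2(\Omega)$, the convergence also holds in $H^1_0(\Omega)$. The function $v_*=u_*+\log\lambda_*$ belongs to $\K(\Omega)$, and $v_*-V$ is bounded by (i). So \eqref{sing} follows from Lemma~\ref{le:limit}.
\end{proof}

We shall also need that \eqref{sing} is uniform.

\begin{proposition}\label{pr:unif}
The convergence $w(x)\to0$ as $x\to0$ is uniform over all singular solutions in all the domains $\Omega_s$, $s\in[0,1]$.
\end{proposition}

\begin{proof}
Otherwise there are singular solutions $V+w_k$ and $t_k\to-\infty$ with $\inf_k\|w_k(t_k,\cdot)\|_\infty>0$. By Lemma~\ref{le:two}, the $w_k$ are uniformly bounded, and we may assume that $w_k\to w$ in $C^2_{\rm loc}(B_\rho\setminus\{0\})$. By Lemma~\ref{le:limit}, $w\to0$ at the origin, so its functional satisfies $E(-\infty)=0$. Each $E_k$ is nonnegative and nondecreasing. Hence, for all $T>0$ and $t<\log\rho$,
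$$
\limsup_{k\to\infty}\bigl(E_k(t_k+T)-E_k(t_k-T)\bigr)\le\lim_{k\to\infty}E_k(t)=E(t).
$$
Letting $t\to-\infty$ we obtain \eqref{flat}, and Lemma~\ref{le:limit} gives a contradiction.
\end{proof}

\section{The case $3\le N\le9$}\label{sec4}

\subsection{The linear problem near the origin}
An even function contains only spherical harmonics of even degree $l$. On those of degree $l$, the equation $r^2\Delta\phi+4\kappa\phi=0$ has the solutions $r^d$ with
$$
d(d+2\kappa)=l(l+N-2)-4\kappa.
$$
For $l=2$ the right hand side equals $4$. Setting $\gamma_*:=\sqrt{\kappa^2+4}-\kappa>0$, we see that the roots are
\begin{equation}\label{roots}
-\kappa\pm i\omega\quad\text{if }l=0,\qquad d_l^+\ge\gamma_*\ \text{ and }\ d_l^-<-2\kappa\quad\text{if }l\ge2.
\end{equation}
The next lemma is of a standard type, cf.\ \cite{CHS,DD}.

\begin{lemma}\label{le:model}
Let $-\kappa<\delta<\gamma_*$. There are $\eta,C>0$ with the following property. Let $q,f,g$ be even, with $\|q\|_{L^\infty(B_1)}\le\eta$, $r^{-\delta}f\in L^\infty(B_1)$ and $g\in C(\partial B_1)$. Then there is exactly one even function $\phi\in C(\overline{B_1}\setminus\{0\})$ with $\phi=O(r^\delta)$ such that
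$$
r^2\Delta\phi+(4\kappa+q)\phi=f\quad\text{in }B_1\setminus\{0\},\qquad\phi-g\ \text{ is constant on }\partial B_1.
$$
Moreover, $\|r^{-\delta}\phi\|_\infty\le C(\|r^{-\delta}f\|_\infty+\|g\|_\infty)$.
\end{lemma}

\begin{proof}
By a Neumann series, it suffices to consider $q=0$. Uniqueness then follows from \eqref{roots}: the growth condition forces the spherical mean of a homogeneous solution to vanish, hence also its boundary constant, and it excludes the powers $r^{d_l^-}$. The boundary condition excludes the powers $r^{d_l^+}$.

For existence we may assume that $g=0$, after subtracting the harmonic extension of $g$ cut off near the origin, and that $|f|\le e^{\delta t}$. Write $f=f_0(t)+f_1(t,\theta)$, where $f_0$ is the spherical mean. Since $\delta>-\kappa$, the function
$$
\phi_0(t):=\frac1\omega\int_{-\infty}^te^{-\kappa(t-\tau)}\sin\bigl(\omega(t-\tau)\bigr)f_0(\tau)\,d\tau
$$
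is bounded by $Ce^{\delta t}$, and it solves the problem for $f_0$. On even functions with zero mean we have $-\Delta_\Sp-4\kappa\ge4$. So the Lax--Milgram theorem gives, in this class, a solution $\phi_1$ for $f_1$ on $(-T,0)\times\Sp$ with zero boundary values. Where $y(t):=\|\phi_1(t,\cdot)\|_{L^2(\Sp)}$ is positive, it satisfies
$$
y''+2\kappa y'-4y\ge-Ce^{\delta t}.
$$
Since $\delta^2+2\kappa\delta-4<0$, comparison gives $y\le Ce^{\delta t}$, and local estimates give $|\phi_1|\le Ce^{\delta t}$, uniformly in $T\ge1$. We conclude by letting $T\to\infty$.
\end{proof}

Let $-\kappa<\delta_1<\delta_2<\gamma_*$. Using existence for $\delta_2$, uniqueness for $\delta_1$ and scaling, we see that, if $\|q\|_\infty$ is small, every even solution $\phi=O(r^{\delta_1})$ of $r^2\Delta\phi+(4\kappa+q)\phi=0$ in $\overline{B_\tau}\setminus\{0\}$ satisfies
\begin{equation}\label{improve}
|\phi|\le C(r/\tau)^{\delta_2}\max_{\partial B_\tau}|\phi|.
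\end{equation}
If $V+w$ is a singular solution, this applies to $\phi=w$, with $q=4\kappa R(w)/w$ and $\delta_1=0$. By Proposition~\ref{pr:unif}, the radius $\tau$ can be chosen uniformly. Together with Lemma~\ref{le:two} and elliptic estimates, this gives, for every $\delta\in(0,\gamma_*)$,
\begin{equation}\label{decay}
\sum_{j=0}^3r^j|\nabla^jw|\le C_\delta\,r^\delta\qquad\text{in }\overline{\Omega_s}\setminus\{0\},
\end{equation}
uniformly over all singular solutions and all $s\in[0,1]$.

We call a singular solution $v_*$ \emph{nondegenerate} if zero is the only bounded even solution $\phi\in C^2(\overline\Omega\setminus\{0\})$ of
\begin{equation}\label{jacobi}
\Delta\phi+e^{v_*}\phi=0\quad\text{in }\Omega\setminus\{0\},\qquad\phi\ \text{ is constant on }\partial\Omega.
\end{equation}
By \eqref{improve}, one obtains the same notion if boundedness is replaced with $\phi=O(r^\delta)$, for any $\delta\in(-\kappa,\gamma_*)$. For the rest of the paper we fix
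$$
0<\gamma<\min\{\gamma_*,\kappa/2\},\qquad\beta:=\kappa-\gamma\in(\kappa/2,\kappa).
$$

\subsection{Classical solutions near a nondegenerate singular solution}
Let $U$ be the entire radial solution of $-\Delta U=e^U$ with $U(0)=0$, and let $W:=U-V$.

\begin{lemma}\label{le:U}
We have $r^2e^U<2N$ in $\R^N$, $|W|+r|\nabla W|\le Cr^{-\kappa}$ for $r\ge1$, and
$$
I:=\int_{\R^N}r^{-\kappa+i\omega}\,e^VR(W)\,dx\ne0.
$$
\end{lemma}

\begin{proof}
As $U$ is decreasing, $-r^{N-1}U_r\ge r^Ne^U/N$, and so $e^{-U}\ge1+r^2/(2N)$. As a function of $t$, $W$ solves $W''+2\kappa W'+4\kappa W=-4\kappa R(W)$. By \eqref{mono}, the proper function $\frac12W'^2+4\kappa R(W)$ is a Lyapunov function, and LaSalle's principle gives $(W,W')\to0$ as $t\to+\infty$. Let
$$
J(t):=e^{(\kappa+i\omega)t}\bigl(W'+(\kappa-i\omega)W\bigr),\qquad\text{so that}\qquad J'=-4\kappa\,e^{(\kappa+i\omega)t}R(W).
$$
The modulus $|J|$ is comparable to $e^{\kappa t}(|W|+|W'|)$, which never vanishes, and $|J'|\le C|W||J|$ for $t\ge0$. Since $W\to0$, this first gives $|J|\le Ce^{\kappa t/2}$. Then $W$ is integrable at $+\infty$, and so $J$ has a finite and nonzero limit there. This proves the decay estimate. Finally, $W=2t+O(1)$ and $W'=O(1)$ as $t\to-\infty$. Hence $J(-\infty)=0$ and $I=-|\Sp|\,J(+\infty)\ne0$.
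\end{proof}

In the rest of this subsection, $v_*=V+w_*$ is a nondegenerate singular solution with boundary value $\mu_*$, and constants may depend on it. Let $\chi$ be a smooth radial cutoff with $\chi=1$ in $B_{1/2}$ and $\chi=0$ outside $B_1$. For small $\e>0$ we define
$$
\bar v_\e:=V+w_1+w_2,\qquad w_1(x):=\chi(x/\rho)W(x/\e),\quad w_2(x):=\bigl(1-\chi(x/\e)\bigr)w_*(x).
$$
This function is smooth, since it equals $U(x/\e)-2\log\e$ in $B_{\e/2}$. Moreover, $\bar v_\e=\mu_*$ on $\partial\Omega$ and $e^{\bar v_\e}\le C(\e+r)^{-2}$. We use the norms
$$
\|\phi\|_*:=\sup_\Omega\,(1+r/\e)^\beta|\phi|,\qquad\|f\|_{**}:=\|(\e+r)^2f\|_*.
$$
Away from the origin we have
$$
\Delta\bar v_\e+e^{\bar v_\e}=\sum_{j=1}^2\bigl(\Delta w_j+e^V(e^{w_j}-1)\bigr)+e^V(e^{w_1}-1)(e^{w_2}-1).
$$
By Lemma~\ref{le:U} and \eqref{decay}, the term with $j=1$ is supported in $\{\rho/2\le r\le\rho\}$ and is $O(\e^\kappa)$, while the term with $j=2$ is supported in $\{\e/2\le r\le\e\}$ and is $O(\e^{\gamma-2})$. The last term is supported in $\{r\ge\e/2\}$ and is $O(r^{\gamma-2}(\e/r)^\kappa)$. Consequently,
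\begin{equation}\label{error}
\|\Delta\bar v_\e+e^{\bar v_\e}\|_{**}\le C\e^\gamma.
\end{equation}

\begin{lemma}\label{le:linear}
For small $\e$ and every even $f\in C(\overline\Omega)$, there is a unique even weak solution $\phi\in C^1(\overline\Omega)$ of
\begin{equation}\label{lin}
\Delta\phi+e^{\bar v_\e}\phi=f\quad\text{in }\Omega,\qquad\phi(0)=0,\qquad\phi\ \text{ is constant on }\partial\Omega.
\end{equation}
It satisfies $\|\phi\|_*\le C\|f\|_{**}$, with $C$ independent of $\e$.
\end{lemma}

\begin{proof}
Problem \eqref{lin} reads $\phi=K(e^{\bar v_\e}\phi-f)$, where the operator $Kg:=(-\Delta)^{-1}g-\bigl((-\Delta)^{-1}g\bigr)(0)$ is compact on even continuous functions. By the Fredholm alternative, it suffices to prove the estimate. Suppose that it fails. Then there are $\e_k\to0$ and solutions with $\|\phi_k\|_*=1$ and $\|f_k\|_{**}\to0$. Let $x_k$ be a point where $\|\phi_k\|_*$ is attained. Up to a subsequence, one of the following cases occurs. In each of them, elliptic estimates give a locally uniform limit $\phi$, which is even and, by the choice of $x_k$, not identically zero.

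\emph{Case 1: $\inf_k|x_k|>0$.} Then $\e_k^{-\beta}\phi_k$ converges in $\overline\Omega\setminus\{0\}$ to a solution of \eqref{jacobi} with $|\phi|\le r^{-\beta}$. This contradicts nondegeneracy.

\emph{Case 2: $x_k\to0$ and $|x_k|/\e_k\to\infty$.} Then $(|x_k|/\e_k)^\beta\phi_k(|x_k|\,\cdot)$ converges to a solution of $r^2\Delta\phi+4\kappa\phi=0$ in $\R^N\setminus\{0\}$ with $|\phi|\le r^{-\beta}$. No root in \eqref{roots} has real part $-\beta$, so $\phi=0$, a contradiction.

\emph{Case 3: $|x_k|/\e_k$ is bounded.} Then $\phi_k(\e_k\,\cdot)$ converges to a solution of $\Delta\phi+e^U\phi=0$ in $\R^N$ which vanishes at the origin and at infinity. Its spherical mean is a regular radial solution vanishing at the origin, so it is zero. The coefficient $z(r)$ of a spherical harmonic of degree $l\ge2$ satisfies
$$
z''+\frac{N-1}{r}z'=\frac{l(l+N-2)-r^2e^U}{r^2}\,z,\qquad z(0)=z(\infty)=0.
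$$
Since $r^2e^U<2N\le l(l+N-2)$, the maximum principle gives $z=0$. Hence $\phi=0$, again a contradiction.
\end{proof}

\begin{proposition}\label{pr:glue}
If \eqref{Pv} has a nondegenerate singular solution, then $\Omega$ has the Gelfand property.
\end{proposition}

\begin{proof}
\emph{Step 1: the curve of solutions.} We look for $v_\e=\bar v_\e+\phi$, where $\phi$ solves \eqref{lin} with
$$
f=-\bigl(\Delta\bar v_\e+e^{\bar v_\e}\bigr)-e^{\bar v_\e}R(\phi).
$$
If $\|\phi\|_*,\|\tilde\phi\|_*\le\eta\le1$, then $\|e^{\bar v_\e}(R(\phi)-R(\tilde\phi))\|_{**}\le C\eta\|\phi-\tilde\phi\|_*$. By \eqref{error}, Lemma~\ref{le:linear} and the contraction principle, for a fixed small $\eta$ and all small $\e$ there is a unique solution $\phi_\e$ with $\|\phi_\e\|_*\le\eta$, and
$$
\|\phi_\e\|_*\le C\e^\gamma.
$$
By uniqueness and the implicit function theorem, $\phi_\e\in C(\overline\Omega)$ depends continuously on $\e$. Thus $v_\e$ is a classical solution of \eqref{Pv} with some boundary value $\mu_\e$. We have $v_\e(0)=-2\log\e$, and $v_\e\to v_*$ locally uniformly in $\overline\Omega\setminus\{0\}$. It remains to prove \eqref{osc} for $\lambda_\e=e^{\mu_\e}$.

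\emph{Step 2: an oscillating solution of the linearized equation.} Let $L_*:=\Delta+e^{v_*}$ and $Z(x):=\chi(x/\rho)r^{-\kappa+i\omega}$. By \eqref{roots} and \eqref{decay}, $|L_*Z|\le Cr^{-\beta-2}$. We apply Lemma~\ref{le:linear} to the real and imaginary parts of $-(1-\chi(x/\e))L_*Z$, whose norms $\|\cdot\|_{**}$ are $O(\e^{-\beta})$. The solutions are bounded by $Cr^{-\beta}$. Along a sequence $\e\to0$ we obtain a complex function $\psi=O(r^{-\beta})$, equal to a constant $c$ on $\partial\Omega$, with $L_*(Z+\psi)=0$ in $\Omega\setminus\{0\}$. Choose $b\in\C$ with $|b|=1$ and $\re(bc)=0$. Then $\Phi:=\re\bigl(b(Z+\psi)\bigr)$ satisfies
\begin{equation}\label{Phi}
L_*\Phi=0\ \text{ in }\Omega\setminus\{0\},\qquad\Phi=0\ \text{ on }\partial\Omega,\qquad\Phi=\re\bigl(b\,r^{-\kappa+i\omega}\bigr)+O(r^{-\beta}),
\end{equation}
and $|\nabla\Phi|\le Cr^{-\kappa-1}$ by elliptic estimates.

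\emph{Step 3: expansion of $\mu_\e$.} The difference $\zeta_\e:=v_\e-v_*$ solves $L_*\zeta_\e=-e^{v_*}R(\zeta_\e)$ and equals $\mu_\e-\mu_*$ on $\partial\Omega$. We apply Green's formula to $\zeta_\e$ and $\Phi$ in $\Omega\setminus B_\tau$. For fixed $\e$, the terms on $\partial B_\tau$ are $O(\tau^\kappa|\log\tau|)$ as $\tau\to0$. Therefore
\begin{equation}\label{green}
(\mu_\e-\mu_*)\int_{\partial\Omega}\partial_\nu\Phi\,d\sigma=\int_\Omega\Phi\,e^{v_*}R(\zeta_\e)\,dx.
\end{equation}
With $x=\e y$, the right hand side becomes
$$
\e^\kappa\int_{\Omega/\e}\e^\kappa\Phi(\e y)\,e^{V(y)+w_*(\e y)}R\bigl(\zeta_\e(\e y)\bigr)\,dy.
$$
Now $\zeta_\e=w_1-\chi(x/\e)w_*+\phi_\e$ is bounded from above uniformly in $\e$, so $R(\zeta_\e)\le C\zeta_\e^2$. Moreover, $\zeta_\e(\e y)\to W(y)$ for $y\ne0$, and $|\zeta_\e(\e y)|$ is at most $C(1+|\log|y||)$ for $|y|\le1$ and at most $C|y|^{-\beta}$ for $|y|\ge1$. So the integrand is bounded by $C|y|^{-\kappa-2}(1+|\log|y||)^2$ in $B_1$ and by $C|y|^{-\kappa-2-2\beta}$ outside $B_1$. This majorant is integrable, because $N=2\kappa+2$ and $2\beta>\kappa$. By \eqref{Phi} and dominated convergence, \eqref{green} gives
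$$
(\mu_\e-\mu_*)\int_{\partial\Omega}\partial_\nu\Phi\,d\sigma=\e^\kappa\Bigl(\re\bigl(b\,I\,\e^{i\omega}\bigr)+o(1)\Bigr).
$$
Since $bI\ne0$ by Lemma~\ref{le:U}, the right hand side is nonzero for some small $\e$. Hence the integral on the left, which does not depend on $\e$, is nonzero. Dividing by it and taking exponentials, we obtain \eqref{osc}.
\end{proof}

\subsection{Counting nondegenerate singular solutions}
We first prove an abstract parity lemma.

\begin{lemma}\label{le:parity}
Let $X,Y$ be real Banach spaces, let $\mathcal I\supset[0,1]$ be an open interval, and let $F:\mathcal I\times X\to Y$ be real analytic. Suppose that $\partial_xF$ is everywhere Fredholm of index zero, and that the zero set of $F$ in $[0,1]\times X$ is compact. Let $n(s)$ be the number of regular zeros of $F(s,\cdot)$, i.e., of zeros at which $\partial_xF$ is invertible. Then, outside a finite subset of $[0,1]$, the number $n(s)$ is finite and its parity is constant.
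\end{lemma}

\begin{proof}
Let $F(s_0,x_0)=0$. We claim that $x_0$ has arbitrarily small neighborhoods $\mathcal U$ with the following property: for $s\ne s_0$ close to $s_0$, the number of regular zeros in $\mathcal U$ is finite, its parity does not depend on $s$, and these zeros tend to $x_0$ as $s\to s_0$.

This is clear if $x_0$ is regular. Otherwise, let $k$ be the dimension of the kernel. The Lyapunov--Schmidt reduction identifies the zeros near $(s_0,x_0)$ with those of a real analytic map $g(s,\xi)\in\R^k$ near $(s_0,0)\in\R\times\R^k$, and the regular ones with those where $D:=\det\partial_\xi g\ne0$. Extend $g$ holomorphically, and let $\Gamma$ be the closure of $\{g=0,\ D\ne0\}$ in a complex neighborhood. Then $\Gamma$ is analytic, being the union of those irreducible components of $\{g=0\}$ on which $D\not\equiv0$, see \cite[Chapter 1]{Ch}. By the implicit function theorem, each of these components is a curve on which $s$ is not constant. So the zeros of $D$ and of $s-s_0$ on $\Gamma$ are isolated. Hence, for every small $\eta>0$, there is $\tau>0$ such that, in $\Gamma\cap\{|s-s_0|\le\tau,\ |\xi|\le\eta\}$, these two functions vanish at most at $(s_0,0)$, and there is no point with $|\xi|=\eta$. The projection
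$$
\Gamma\cap\{0<|s-s_0|<\tau,\ |\xi|<\eta\}\to\{s\in\C\,:\,0<|s-s_0|<\tau\}
$$
is then a proper local homeomorphism. Its fibers therefore have a constant finite cardinality, possibly zero, and they tend to $\xi=0$ as $s\to s_0$. For real $s$, the nonreal points of a fiber come in conjugate pairs. This proves the claim.

Now fix $s_0\in[0,1]$. The limit points of regular zeros as $s\to s_0$, $s\in[0,1]\setminus\{s_0\}$, form a compact set. By the claim this set is discrete, hence finite. Choose disjoint neighborhoods of its points as in the claim. By compactness, they contain all regular zeros for $s\ne s_0$ close to $s_0$. So $n(s)$ is finite and of constant parity in a punctured neighborhood of $s_0$ in $[0,1]$. The lemma follows by covering $[0,1]$ with finitely many of the corresponding intervals.
\end{proof}

We now describe the singular solutions as zeros of an analytic map. Fix $\alpha\in(0,1)$ and let $\Sigma:=(-\infty,0]\times\Sp$. Let $X^j$ be the Banach space of functions $w$ on $\Sigma$, even in $\theta$, for which the norm $\|e^{-\gamma t}w\|_{C^{j,\alpha}(\Sigma)}$ is finite, and let $H$ be the space of even functions in $C^{2,\alpha}(\Sp)$. For $h\in H$, the map $(t,\theta)\mapsto e^{t+h(\theta)}\theta$ identifies $\Sigma$ with $\{0<r\le e^{h(\theta)}\}$, and it transforms $r^2\Delta$ into
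$$
\mathcal A_h:=(1+|\nabla_\Sp h|^2)\partial_t^2-2\nabla_\Sp h\cdot\nabla_\Sp\partial_t+\Delta_\Sp+(2\kappa-\Delta_\Sp h)\partial_t.
$$
We define $\mathcal F:H\times X^2\times\R\to X^0\times H$ by
$$
\mathcal F(h,w,\mu):=\bigl(\mathcal A_hw+4\kappa(e^w-1),\ w(0,\cdot)+\log(4\kappa)-2h-\mu\bigr).
$$
This map is real analytic, because $X^0$ is a Banach algebra. The domain $\Omega_s$ corresponds to $h_s:=-\frac12\log P_s|_\Sp$, which is analytic in $s$ near $[0,1]$. By Lemma~\ref{le:cone} and \eqref{decay}, the zeros of $\mathcal F(h_s,\cdot,\cdot)$ are exactly the singular solutions in $\Omega_s$.

\begin{lemma}\label{le:fred}
The derivative $\partial_{(w,\mu)}\mathcal F$ is everywhere Fredholm of index zero. At a singular solution, it is invertible if and only if the solution is nondegenerate.
\end{lemma}

\begin{proof}
The derivative maps $(\phi,c)$ to $(f,g):=(\mathcal A_h\phi+4\kappa e^w\phi,\ \phi(0,\cdot)-c)$. In the original variables, Lemma~\ref{le:model} applies in a small ball, with $\delta=\gamma$, $q=4\kappa(e^w-1)$ and the values of $\phi$ as boundary data. Together with Schauder estimates, it gives a compact set $\Sigma'\subset\Sigma$ such that
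$$
\|\phi\|_{X^2}\le C\bigl(\|f\|_{X^0}+\|g\|_H+|c|+\|\phi\|_{L^\infty(\Sigma')}\bigr).
$$
The last two terms are compact, so the derivative has finite dimensional kernel and closed range. The index of such operators is locally constant, hence independent of $(h,w,\mu)$. For $h=0$ and $w=0$, the derivative is invertible by Lemma~\ref{le:model} and Schauder estimates, so the index is zero. Finally, at a singular solution the kernel consists of the even solutions of \eqref{jacobi} which are $O(r^\gamma)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm2}]
We apply Lemma~\ref{le:parity} to $F(s,w,\mu):=\mathcal F(h_s,w,\mu)$. Its zero set over $[0,1]$ is compact, by the bound on $\mu$ in Lemma~\ref{le:two}, by \eqref{decay} with $\delta\in(\gamma,\gamma_*)$ and by the Arzel\`a--Ascoli theorem.

For $s=0$ the domain is the unit ball, and every singular solution is radial by Lemma~\ref{le:cone}. Then $0\le E=-\frac12w_t^2-4\kappa R(w)$, so $w$ vanishes near the origin, and hence everywhere by uniqueness for the ordinary differential equation. Thus $V$ is the only singular solution, and it is nondegenerate by Lemma~\ref{le:model}. By compactness and the implicit function theorem, $n(s)=1$ for all small $s$. Consequently, $n(s)$ is odd for all but finitely many $s\in[0,1]$. For these $s$ there is a nondegenerate singular solution in $\Omega_s$, by Lemma~\ref{le:fred}, and Proposition~\ref{pr:glue} gives the Gelfand property.

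Let $\mathcal G$ be the set of admissible $P$ for which $\{P<1\}$ has a nondegenerate singular solution. Letting $s\to1$ above, we see that $\mathcal G$ is dense. It is open by the implicit function theorem for $\mathcal F$, with $h$ as a parameter. In view of Proposition~\ref{pr:glue}, this completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\mathcal Z$ be the set of $c\in(0,\infty)^N$ for which the ellipsoid $\{\sum_ic_ix_i^2<1\}$ has no nondegenerate singular solution. This set is invariant under permutations of the coordinates, and it is relatively closed by the implicit function theorem. After a permutation, the segment from $(1,\dots,1)$ to any $c$ is a path of the form \eqref{path}, so it meets $\mathcal Z$ in a finite set. Using polar coordinates centered at $(1,\dots,1)$, we conclude that $\mathcal Z$ has measure zero. Both assertions now follow from Proposition~\ref{pr:glue}, with $c_i=a_i^{-2}$.
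\end{proof}

\begin{thebibliography}{99}

\bibitem{BeN} H.~Berestycki and L.~Nirenberg. On the method of moving planes and the sliding method. \emph{Bol. Soc. Brasil. Mat.}, 22:1--37, 1991.

\bibitem{BVV} M.-F.~Bidaut-V\'eron and L.~V\'eron. Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations. \emph{Invent. Math.}, 106:489--539, 1991.

\bibitem{BCNW} A.~Boscaggin, F.~Colasuonno, B.~Noris, and T.~Weth. A supercritical elliptic equation in the annulus. \emph{Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire}, 40:157--183, 2023.

\bibitem{BV} H.~Brezis and J.~L. V\'azquez. Blow-up solutions of some nonlinear elliptic problems. \emph{Rev. Mat. Univ. Complut. Madrid}, 10:443--469, 1997.

\bibitem{BuN} C.~Budd and J.~Norbury. Semilinear elliptic equations and supercritical growth. \emph{J. Differential Equations}, 68:169--197, 1987.

\bibitem{BT} B.~Buffoni and J.~Toland. \emph{Analytic Theory of Global Bifurcation}. Princeton University Press, 2003.

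\bibitem{CHS} L.~Caffarelli, R.~Hardt, and L.~Simon. Minimal surfaces with isolated singularities. \emph{Manuscripta Math.}, 48:1--18, 1984.

\bibitem{Ch} E.~M. Chirka. \emph{Complex Analytic Sets}. Kluwer, 1989.

\bibitem{CM} C.~Cowan and A.~Moameni. On supercritical elliptic problems: existence, multiplicity of positive and symmetry breaking solutions. arXiv:2206.12752.

\bibitem{CR} M.~G. Crandall and P.~H. Rabinowitz. Some continuation and variational methods for positive solutions of nonlinear elliptic eigenvalue problems. \emph{Arch. Rational Mech. Anal.}, 58:207--218, 1975.

\bibitem{D73} E.~N. Dancer. Global structure of the solutions of non-linear real analytic eigenvalue problems. \emph{Proc. London Math. Soc.}, 27:747--765, 1973.

\bibitem{D00} E.~N. Dancer. Infinitely many turning points for some supercritical problems. \emph{Ann. Mat. Pura Appl.}, 178:225--233, 2000.

\bibitem{D08} E.~N. Dancer. Finite Morse index solutions of exponential problems. \emph{Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire}, 25:173--179, 2008.

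\bibitem{DF} E.~N. Dancer and A.~Farina. On the classification of solutions of $-\Delta u=e^u$ on $\R^N$: stability outside a compact set and applications. \emph{Proc. Amer. Math. Soc.}, 137:1333--1338, 2009.

\bibitem{DD} J.~D\'avila and L.~Dupaigne. Perturbing singular solutions of the Gelfand problem. \emph{Commun. Contemp. Math.}, 9:639--680, 2007.

\bibitem{Fa} A.~Farina. Stable solutions of $-\Delta u=e^u$ on $\R^N$. \emph{C. R. Math. Acad. Sci. Paris}, 345:63--66, 2007.

\bibitem{Ge} I.~M. Gelfand. Some problems in the theory of quasilinear equations. \emph{Amer. Math. Soc. Transl. (2)}, 29:295--381, 1963.

\bibitem{GNN} B.~Gidas, W.-M. Ni, and L.~Nirenberg. Symmetry and related properties via the maximum principle. \emph{Comm. Math. Phys.}, 68:209--243, 1979.

\bibitem{GG} F.~Gladiali and M.~Grossi. The H\'enon equation beyond the critical Sobolev exponent. arXiv:2610.39976.

\bibitem{GW} M.~Gr\"uter and K.-O. Widman. The Green function for uniformly elliptic equations. \emph{Manuscripta Math.}, 37:303--342, 1982.

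\bibitem{JL} D.~D. Joseph and T.~S. Lundgren. Quasilinear Dirichlet problems driven by positive sources. \emph{Arch. Rational Mech. Anal.}, 49:241--269, 1973.

\bibitem{Mi} Y.~Miyamoto. Infinitely many non-radial singular solutions of $\Delta u+e^u=0$ in $\R^N\setminus\{0\}$, $4\le N\le10$. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 148:133--147, 2018.

\bibitem{Ra} P.~H. Rabinowitz. Some global results for nonlinear eigenvalue problems. \emph{J. Funct. Anal.}, 7:487--513, 1971.

\bibitem{Re} Y.~R\'eba\"\i. Solutions of semilinear elliptic equations with one isolated singularity. \emph{Differential Integral Equations}, 12:563--581, 1999.

\bibitem{WW} K.~Wang and J.~Wei. Analysis of blow-up locus and existence of weak solutions for nonlinear supercritical problems. \emph{Int. Math. Res. Not. IMRN}, 2015.

\end{thebibliography}

\end{document}
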